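\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\pf}{\partial^\flat}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}
\title[Blow-up for the Oldroyd-B model with positive conformation]
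{Blow-up under smooth forcing for the planar Oldroyd-B model with positive conformation tensor and for viscous non-resistive MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35B44, 76A10, 76W05}
\keywords{incompressible Oldroyd-B model, non-resistive MHD, finite time blow-up.}

\begin{abstract}
We prove that a smooth solution of the two-dimensional incompressible Oldroyd-B model, with or without damping, can blow up in finite time although its conformation tensor is positive definite at all earlier times. The fluid starts from rest, and both equations are driven by compactly supported sources which are $C^\infty$ through the singular time. The velocity stays bounded and the stress becomes infinite. The same holds for the planar viscous non-resistive MHD system. The proof iterates a nonlinear instability of two thin stress sheets that slide past each other.
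\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the incompressible upper convected Oldroyd-B model in $\RR^2$,
\begin{equation}\label{OB}
\begin{cases}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla p=\mu_1\nabla\cdot\tau+f_u,\\
\tau_t+u\cdot\nabla\tau+a\tau-\nabla u\,\tau-\tau(\nabla u)^\top=\mu_2D(u)+f_\tau,\\
\nabla\cdot u=0.
\end{cases}
\end{equation}
The unknowns are the velocity $u$, the pressure $p$ and the symmetric extra stress $\tau$. We write $(\nabla u)_{ij}=\partial_ju_i$, and $D(u)$ is the symmetric part of $\nabla u$. The constants $\nu,\mu_1,\mu_2$ are positive, $a\ge0$ is the damping rate, and $f_u,f_\tau$ are given sources. The \emph{conformation tensor}
$$\mathbf C=\tau+\tfrac{\mu_2}{2}I$$
is a second moment of the polymer distribution, so physical states satisfy $\mathbf C\ge0$. This sign makes the energy $\int|u|^2+\mu_1\operatorname{tr}\tau$ control the stress on bounded sets, and it makes the elastic force restoring on short waves.

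Local strong solutions go back to Guillop\'e and Saut \cite{GS}. For $a>0$, small solutions are global in critical Besov spaces by Chemin and Masmoudi \cite{CM} and Zi, Fang and Zhang \cite{ZFZ}. For $a=0$, Zhu \cite{Zhu} obtained small global solutions in Sobolev spaces, and Chen and Hao \cite{CH} reached the critical regularity in all dimensions $d\ge2$. For large data, Lions and Masmoudi \cite{LM} built weak solutions of the corotational variant, and planar global regularity results hold when stress diffusion is added \cite{CK,ER}. For \eqref{OB} itself one has continuation criteria \cite{CM,LMZ,Peng}; in the plane a solution continues as long as the stress is bounded.

Whether the stress of a smooth planar solution with $\mathbf C\ge0$ can become unbounded is a basic question on the model; see \cite{RT}. The same question stands for the viscous non-resistive MHD system
\begin{equation}\label{MHD}
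\begin{cases}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla p=B\cdot\nabla B+f_u,\\
B_t+u\cdot\nabla B-B\cdot\nabla u=f_B,\qquad \nabla\cdot u=\nabla\cdot B=0,
\end{cases}
\end{equation}
which corresponds to $a=0$ and $\mu_1\mathbf C=B\otimes B$; see \cite{LXZ} for small solutions. In three dimensions the smoothly forced Navier--Stokes equations already have singular solutions, by the construction of OpenAI (see \cite{LR}). In the plane they have none, so a singularity of \eqref{OB} must come from elasticity.

Our main results are the following.

\begin{theorem}\label{main}
Let $\nu,\mu_1,\mu_2,T>0$ and $a\ge0$. There are sources $f_u$ and $f_\tau=f_\tau^\top$ in $C_c^\infty(\RR^2\times(0,\infty))$ with the following property. The solution $(u,\tau)$ of \eqref{OB} with zero initial data is smooth on $\RR^2\times[0,T)$ and supported in a fixed ball, its conformation tensor is positive definite for $t<T$, and
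$$\sup_{t<T}\big(\|u(t)\|_{L^\infty}+\|\tau(t)\|_{L^q}\big)<\infty\quad(1\le q<\infty),\qquad
\lim_{t\uparrow T}\|\tau(t)\|_{L^\infty}=\infty .$$
\end{theorem}

\begin{theorem}\label{mainMHD}
Let $\nu,T>0$. There are $f_u,f_B\in C_c^\infty(\RR^2\times(0,\infty))$ with $\nabla\cdot f_B=0$ such that the solution of \eqref{MHD} with zero initial data is smooth on $\RR^2\times[0,T)$ and supported in a fixed ball, $u$ is bounded, and $\|B(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$.
\end{theorem}

\begin{remark}
Viscosity, damping and the sign of $\mathbf C$ therefore give no bound on $\|\tau\|_{L^\infty}$ in terms of any number of derivatives of the data and the sources. We do not settle the unforced problem, and our proof needs a source in each equation. The source $f_\tau$ plants the seeds of the cascade. It also drives the smallest eigenvalue of $\mathbf C$ to zero near the singular point as $t\uparrow T$, against the relaxation if $a>0$. If $a=0$ and one starts from a smooth $\mathbf C\ge0$ vanishing on a ball, the proof gives $f_\tau$ arbitrarily small in any prescribed $C^k$ norm.
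\end{remark}

We add infinitely many layers, each amplified by the previous one, and leave only smooth errors to the sources. This strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see \cite{Lain} for an account. Alp\"oge and Buckmaster \cite{AB} used it to obtain blow-up for the inviscid Boussinesq system with sources smooth in space and time. In those works a layer is a short wave which grows by a linear mechanism. When $\mathbf C\ge0$, viscosity and tension both oppose short waves, and a different building block is needed.

Ours is a pair of sheets. A saddle point of the flow stretches a tiny smooth loop of field lines into two parallel sheets under tension. If the saddle is strongly sheared, the sheets slide past each other. They are almost inextensible, so their relative speed $V$ is almost independent of the position $x$ along them, and the shear in a gap of width $h(x)$ is $V/h$. Where the gap is thin, the excess friction stretches both sheets and thins it further. In a slow time $\sigma$ this gives
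\begin{equation}\label{neck}
\partial_\sigma h+\partial_x(hW[h])=0,\qquad V[h]=\av{1/h}^{-1},\quad W[h]=V[h]^2\,\partial_x^{-1}(1/h).
\end{equation}
The instability of $h\equiv1$ is akin to the one found by Frenkel and Halpern \cite{FH} for a sheared interface carrying a surfactant. We integrate \eqref{neck} explicitly and lead an exponentially small corrugation to a narrow neck of prescribed shape. The stream function in the gap is $V(y^2/2h-h/8)$. It has a saddle at the neck, faster and more sheared than the first, and the process restarts there.

Section \ref{S2} fixes the scales and solves \eqref{neck}. Section \ref{S3} justifies \eqref{neck} for periodic sheets of positive thickness, with exponentially small errors. Section \ref{S4} places these sheets in a given saddle and proves the theorems. Two calculus lemmas are in the Appendix.

\medskip
\noindent\textbf{Notations.}
On $\TT=\RR/2\pi\mathbb Z$, $\av f$ is the mean, $\partial_x^{-1}f$ is the mean-free primitive of $f-\av f$, and $\cH$ is the Fourier multiplier $i\sgn k$. We put $\nabla^\perp=(\partial_2,-\partial_1)$. The function $\chi\in C_c^\infty(-1,1)$ is even, takes values in $[0,1]$ and equals $1$ on $[-\frac12,\frac12]$. Positive constants $c,C$ never depend on the large parameter $N$.

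\section{Saddles, necks and spaces of holomorphic functions}\label{S2}

\subsection{Saddles}
After rescaling space and translating time, we may assume that $\nu=1$ and work on $-T\le t\le0$. For $u=\nabla^\perp\psi$ and $B=\nabla^\perp A$ put
$$\mathcal V(\psi,A)=(\partial_t+u\cdot\nabla)\Delta\psi-\Delta^2\psi-e^{-at}B\cdot\nabla\Delta A,\qquad
\mathcal T(\psi,A)=(\partial_t+u\cdot\nabla)A .$$
We shall make $B$ blow up while $\mathcal V$ and $\mathcal T$ stay smooth.

Each layer has one large parameter $N$. Set
$$\delta=N^{-100},\quad \varrho=N^{-p_1},\quad \kappa=N^{p_2},\quad \theta=N^{-p_3},\quad S=N^{p_4},\quad R=e^{N/\sqrt{\log N}} .$$
The exponents $100\ll p_1\ll p_2\ll p_3\ll p_4$ are absolute constants, chosen in this order. The numbers $\delta,\varrho,\kappa,\theta,S$ will be the width of the neck, a radius of analyticity in time, the stiffness of the sheets, their thickness, and the ratio of shear to strain. We write $L$ for any bound $\varrho^{-C}$ with absolute $C$; thus $L\le\kappa^{1/100}$.

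The model saddle is
$$H_0(x,y)=\frac{y^2}{2\Theta(x)}-\frac{\Theta(x)}8,\qquad \Theta(x)=\frac{1+\sqrt{1+x^2}}2 .$$
Its unstable curve is the line $y=x/4$, and nothing is compressed along that line:
\begin{equation}\label{model}
H_0\big(x,\tfrac x4+\eta\big)=-\tfrac18+w_0(x)\eta+\frac{\eta^2}{2\Theta(x)},\qquad w_0=\frac{x}{4\Theta},\quad 0<w_0'\le w_0'(0)=\tfrac14 .
\end{equation}

\begin{definition}\label{saddle}
Let $\psi,A$ be smooth on $\RR^2\times[-T,0]$ and even in space. They have an \emph{$N$-saddle} if the following holds after a rotation, for some $\ell\in[R^{-1},1]$ and $\omega\in[S,R]$. Write
$$\psi=\omega\ell^2S^{-1}H(x,y,\omega t),\qquad (x,y)=(x_1/\ell,\,Sx_2/\ell).$$
On the \emph{window} $\mathcal W=\{|x|\le N^2,\ |y-x/4|\le\frac18,\ -5N\le\omega t\le0\}$:
\begin{itemize}
\item[(S1)] $A$ is constant;
\item[(S2)] $|\partial_{x,y}^\beta(H-H_0)|\le N^{-20}$ for $|\beta|=1,2$;
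\item[(S3)] $|\partial^\beta_{x_1,x_2,t}\psi|\le C_\beta R^{1+|\beta|}$ for all $\beta$;
\item[(S4)] the spatial Taylor coefficients of $\psi$ at the origin extend holomorphically to the $\varrho/\omega$-neighbourhood of the time interval. There they obey the bounds in (S2) and (S3), and the derivative of $H_{yy}(0,0,\cdot)$ is at most $1$ in modulus.
\end{itemize}
Here $(C_\beta)$ is a fixed family of absolute constants, determined in Subsection \ref{new}.
\end{definition}

\subsection{The neck}
Define $h_*$ on $\TT$ by
$$\frac1{h_*(x)}=c_*\Big(1+\frac{1}{\delta\,\Theta(2\delta^{-2}\sin\frac x2)}\Big),\qquad \av{h_*}=1 .$$
The last fraction has mean $O(\delta|\log\delta|)$. Hence $c_*$, $\max h_*$ and $\av{1/h_*}$ are $1+o(1)$, and $\delta_*:=h_*(0)=\min h_*=(1+o(1))\delta$. Also
\begin{equation}\label{shape}
h_*(\delta^2x)/\delta_*=\Theta(x)+O(\delta N^6)\quad\text{in }C^2(|x|\le N^3).
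\end{equation}

\begin{lemma}\label{necklemma}
There is a function $\fh(x,\zeta)$ on $\TT\times[0,1]$, even in $x$, with $\fh(\cdot,0)=1$ and $\fh(\cdot,1)=h_*$, such that $h_\mu=\fh(x,\mu e^\sigma)$ solves \eqref{neck} for $\sigma\le0$ and $\mu\in[0,1]$. It is holomorphic on a $\delta^C$-neighbourhood of $\TT\times[0,1]$. There $|\fh|\le4$, $\operatorname{Re}\fh\ge c\delta$, and
\begin{equation}\label{neckbounds}
\Big|\frac1\fh-1\Big|\le\frac{C|\zeta|}{|1-\zeta|+\delta},\qquad
|\fh-1|+|V[\fh]-1|+\Big\langle\Big|\frac1\fh-1\Big|\Big\rangle\le C|\zeta| .
\end{equation}
\end{lemma}

\begin{proof}
Put $z=\int_0^xh_*$ and $\mathsf H(z)=h_*(x)$. Then $\av{\mathsf H^{-1}}_z=1$ and $\av{\mathsf H^{-2}}_z=1+o(1)$. For $q\in[0,1]$ let $h=\mathsf p(q)+q\mathsf H(z)$, where $\mathsf p\ge0$ is fixed by $\av{1/h}_z=1$. Regard $h$ as a function of $x=\int_0^zdz/h$. Then $\mathsf p(0)=1$, $\mathsf p(1)=0$ and $V=V[h]=\av{h^{-2}}_z^{-1}\le1$. Differentiating the constraint gives
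$$\mathsf p'=-V\av{\mathsf H/h^2}_z,\qquad\text{that is,}\qquad q\mathsf p'=\mathsf p-V .$$
Thus $|\mathsf p'|\le\max\mathsf H$, so $h\ge\frac13$ for $q\le\frac12$. For $q\ge\frac12$ we have $h\ge\mathsf H/2$. In both cases $V\ge\frac15$, and therefore $-\mathsf p'\ge c$. It follows that $|h-1|\le Cq$ and $h\ge c(1-q+\delta)$.

Let $q$ evolve by $dq/d\sigma=Vq$. At fixed $z$ we get $\partial_\sigma h=V(h-V)$. The velocity $\partial_\sigma x$ is odd, and its $x$-derivative is $-\partial_\sigma h/h=V^2/h-V$. So it equals $W[h]$, which proves \eqref{neck}. The variable $\zeta=q\exp\big(-\int_q^1(V^{-1}-1)\frac{dq}q\big)$ satisfies $d\zeta/d\sigma=\zeta$ and $c\le d\zeta/dq\le C$. This defines $\fh$ and gives the bounds for real arguments.

The function $h_*$ is holomorphic in a strip of width $\delta^C$. We have used a fixed number of implicit functions, with all derivatives and inverse Jacobians bounded by $\delta^{-C}$. Hence $(\fh-1)/\zeta$ is holomorphic and bounded by $\delta^{-C}$ on a $\delta^C$-neighbourhood. By Cauchy's inequalities the real bounds persist on a smaller neighbourhood of this kind.
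\end{proof}

\subsection{Spaces of holomorphic functions}\label{spaces}
Here and in Section \ref{S3}, $x,y,t$ are rescaled variables. Put $\varrho_1=\varrho\delta^{3/2}$. We are given an interval $I=[t_1,0]$ and functions $\gamma(t),\alpha(t)$, real on $I$ and holomorphic on its $\varrho_1$-neighbourhood, such that
\begin{equation}\label{hyp}
|\gamma-1|,\ |\arg\alpha|\le\tfrac1{10},\qquad S^{-2}\le|\alpha|\le\theta^2,\qquad
\sigma(t_1)=-N^2,\quad\text{where }\ \sigma(t)=\int_0^t\frac{\gamma^2}{2\kappa}.
\end{equation}
Let $\Xi(\sigma)=e^\sigma/(1-e^\sigma+\delta)$, so that $\int_{-\infty}^0\Xi\le2|\log\delta|$. With $C_1$ a large absolute constant and $0<\varsigma\le1$, define
\begin{gather*}
r(t)=\delta^{C_1}\exp\Big(-C_1\int_{-\infty}^{\sigma(t)}\Xi\Big),\qquad
\Omega_\varsigma=\{\dist(t,I)<\varsigma\varrho_1,\ |\operatorname{Im}x|<\varsigma r(t)\},\\
\|f\|_\varsigma=\sup_{\Omega_\varsigma}|e^{-\sigma}f| .
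\end{gather*}
For complex $t$, $r$ is evaluated at the nearest point of $I$. All functions are holomorphic and $2\pi$-periodic in $x$. Since $r\ge\delta^{3C_1}$, we may choose $p_1$ so that $\varrho\le N^{-10}\min r$.

We often omit the index $\varsigma$, with the convention that \emph{each estimate may lower $\varsigma$ by $CN^{-7}$}. In this sense $\partial_x,\partial_t,\partial_x^{-1},\cH$ have norm at most $L$, the operator $\int_{t_1}^t$ has norm at most $C\kappa$, and $\|fg\|\le C\|f\|\|g\|$.

Our iterations lose derivatives. As in Neishtadt's averaging method \cite{Nei}, we stop them after many steps, when the defect is exponentially small.

\begin{lemma}\label{iter}
Let $E_0\subset E_1\subset\dots\subset E_{n+1}$ be complex Banach spaces with decreasing norms. Suppose that $\Gamma$ maps the unit ball of each $E_j$, $j\le n$, holomorphically into the ball of radius $\frac18$ of $E_{j+1}$. Then $f=\Gamma^n(0)$ satisfies $\|\Gamma(f)-f\|_{E_{n+1}}\le4^{-n}$.
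\end{lemma}

\begin{proof}
By Cauchy's inequality, $\Gamma$ is $\frac14$-Lipschitz from the ball of radius $\frac12$ of $E_j$ to $E_{j+1}$.
\end{proof}

We always take $n=\lceil N^2\rceil$. The point $f$ depends holomorphically on any parameter on which $\Gamma$ does.

\section{Two periodic sheets in a shear flow}\label{S3}

Fix a smooth function $\fa_0$, constant on $(-\infty,\frac13]$ and zero on $[\frac23,\infty)$, with $\int(\fa_0')^2=1$. Put
$$\fa(m)=\fa_0\big((|m|-\tfrac12)/\theta\big),\qquad J_\pm=\pm[\tfrac12,\tfrac12+\theta],\qquad d\pi=\theta\,\fa'(m)^2dm .$$
Then $\pi$ is a probability measure on each $J_\pm$. The sheets consist of the graphs $y=Y(x,m,t)$, $m\in J_+\cup J_-$, with $Y$ increasing in $m$. The function $A$ equals $\fa(m)$ on these graphs and is continuous and locally constant elsewhere. With $\Delta_\alpha=\alpha^2\partial_x^2+\partial_y^2$, the Stokes equation is
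\begin{equation}\label{stokes}
\Delta_\alpha^2\psi+\kappa\theta\,\nabla^\perp A\cdot\nabla\Delta_\alpha A=0 .
\end{equation}
Its source can be written as
$$\nabla^\perp A\cdot\nabla\Delta_\alpha A=\partial_x\partial_y(A_y^2-\alpha^2A_x^2)-(\partial_y^2-\alpha^2\partial_x^2)(A_xA_y).$$
On the $k$th Fourier mode, $k\neq0$, the Green function of $\Delta_\alpha^2$ is
\begin{equation}\label{green}
\mathsf G_k(y)=(1+\alpha|ky|)\,e^{-\alpha|ky|}/(4\alpha^3|k|^3).
\end{equation}
Let $b=1/\partial_mY$. We obtain the following solution of \eqref{stokes}; the formula also covers $k=0$:
\begin{equation}\label{psiY}
\psi[Y]=\kappa\sum_{k}\int\Big\langle e^{ik(x-x_*)-\alpha|k|\epsilon(y-Y_*)}(y-Y_*)b_*
\Big[\frac{i\sgn k}{4\alpha}\big(1-\alpha^2(\partial_xY_*)^2\big)-\frac\epsilon2\partial_xY_*\Big]\Big\rangle_{x_*}d\pi(m_*).
\end{equation}
A star means evaluation at $(x_*,m_*)$. The sign $\epsilon$ is $+1$ or $-1$ according as $(x,y)$ lies above or below the graph with label $m_*$; on the graph with label $m$ it is $\sgn(m-m_*)$.

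Let us justify the series. For $|y|,|Y|\le C$, move the $x_*$ contour to $\operatorname{Im}x_*=\operatorname{Im}x-N^{-7}r\sgn k$. The exponential is then at most $\exp(-|k|(N^{-7}r-C|\alpha|))$. So the series converges, and is holomorphic in $y$, whenever $|\alpha|\le1/L$. For real data, the contribution of one graph agrees with its Stokes potential when $y$ is beyond the extreme values of that graph. By analyticity it agrees on the whole corresponding side.

For functions that also depend on $m\in J_\pm$, let $\|f\|_{\varsigma,k}=\max_{j\le k}\sup_m\|(\theta\partial_m)^jf\|_\varsigma$. The main result of this section solves the equation of motion of the sheets, with an extra source $g$ needed later.

\begin{proposition}\label{cell}
Assume \eqref{hyp}. Let $k\ge1$, $N\ge N(k)$ and $N^{-1}\le\varsigma\le\frac12$. For $\dist(\mu,[0,1])<\kappa^{-4}$ and $\|g\|_{\varsigma,k}<\theta^2$ there are $Y$ and $U_0(t)$, holomorphic in $(\mu,g)$, with $\|Y-m\|_{\varsigma/2,k}+\|U_0\|_{\varsigma/2}\le N^C$ and
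\begin{equation}\label{kin}
\Big\|\partial_tY+\partial_x\Big[\frac\gamma2Y^2+U_0Y+\psi[Y](x,Y)\Big]-g\Big\|_{\varsigma/2,k}\le e^{-N^2/2}.
\end{equation}
On $J_\pm$ we have $|Y\mp h_\mu/2|+|\partial_mY-1|\le\kappa^{-1/6}$. Between the sheets, up to a function of $t$,
\begin{equation}\label{gap}
\frac\gamma2y^2+U_0y+\psi[Y]=\gamma V[h_\mu]\Big(\frac{y^2}{2h_\mu}-\frac{h_\mu}8\Big)+O(\kappa^{-1/6}),
\end{equation}
where the error is holomorphic, with this bound, on $\Omega_{\varsigma/2}\times\{|y|<3\}$. The construction does not depend on $k$ or $\varsigma$. It preserves reality, commutes with $(x,y,m)\mapsto-(x,y,m)$, and gives $Y=m$, $U_0=0$ when $(\mu,g)=(0,0)$.
\end{proposition}

The proof rests on two lemmas. The first says that the linearization $\mathcal L$ of the left side of \eqref{neck} at $h_\mu$ grows no faster than $e^\sigma$, up to a power of $N$.

\begin{lemma}\label{linear}
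Let $\dist(\mu,[0,1])<\kappa^{-1}$. The solution of $\mathcal L\eta=F$, $\eta|_{t=t_1}=0$, is holomorphic in $\mu$ and satisfies $\|\eta\|\le L\|F\|$.
\end{lemma}

\begin{proof}
Write $h,V,W$ for $h_\mu,V[h_\mu],W[h_\mu]$. We have $\av\eta=\int\av F\,d\sigma$. After subtracting this mean from $\eta$, we may assume that $F=\partial_xF_1$. Seek $\eta=\partial_x(h\xi)$. By \eqref{neck}, the equation becomes
\begin{equation}\label{xi}
\xi_\sigma+W\xi_x-W_x\xi+W'[h]\eta=F_1/h .
\end{equation}
Let $j=\xi_x$. An integration by parts gives $V'[h]\eta=V^2\av{\eta/h^2}=2V^2\av{j(1/h-1)}$. Differentiate \eqref{xi} and use $W_x=V^2/h-V$. The terms containing $\xi$ itself cancel:
\begin{equation}\label{j}
j_\sigma+Wj_x=\frac{V^2}hj-2V^2\Big(\frac{2V}h-1\Big)\Big\langle j\Big(\frac1h-1\Big)\Big\rangle+\partial_x\frac{F_1}h .
\end{equation}
This equation preserves the condition $\av j=0$.

We solve it along backward characteristics, going from $t$ straight to $I$ and then along $I$. For real $\mu$ and $t$, the function $W$ is real on $\TT$, and $|W_x|\le C\Xi$ by \eqref{neckbounds}. Hence $|\operatorname{Im}x|/r$ does not increase backward in time if $C_1$ is large. Complex $\mu$ and $t$ move the characteristics by at most $L/\kappa\ll N^{-7}r$. So the characteristics stay in the domain, and Picard iteration solves \eqref{j}.

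By \eqref{neckbounds}, the two linear terms on the right of \eqref{j} add up to at most $(1+C\Xi)\sup_x|j|$ in modulus. Gronwall's lemma gives $\|j\|\le N^2\delta^{-C}L\|F\|$. Finally $\xi=\partial_x^{-1}j+\bar\xi(t)$. By translation invariance, constants solve the homogeneous form of \eqref{xi}. So $\bar\xi$ is found from the mean of \eqref{xi} by one integration in $\sigma$.
\end{proof}

The second lemma treats sheets of zero thickness, with tensions $T_\pm$ and velocities $u_\pm$.

\begin{lemma}\label{thin}
Let $\dist(\mu,[0,1])<\kappa^{-1}$ and let $e=(e_\pm,e_0,e_1)$ satisfy $\|e\|_\varsigma<\kappa^{-2}$. There are $h,T_\pm,u_\pm$ on $\Omega_{\varsigma-N^{-4}}$, holomorphic in $(\mu,e)$, which satisfy
\begin{equation}\label{two}
\begin{gathered}
\partial_tT_\pm+u_\pm\partial_xT_\pm-T_\pm\partial_xu_\pm=e_\pm,\qquad
\partial_th+\tfrac12\partial_x\big(h(u_++u_-)\big)=e_0,\\
\frac{u_+-u_-}h=\gamma+\frac\kappa2\partial_x(T_+-T_-),\qquad \partial_x(T_++T_-)=\partial_xe_1
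\end{gathered}
\end{equation}
up to errors of norm $2^{-N^2}$. Moreover,
\begin{equation}\label{twobounds}
\|h-h_\mu\|+\big\|u_\pm\mp\tfrac\gamma2V[h_\mu]\big\|\le\kappa^{-1/5},\qquad\|T_\pm-1\|\le\kappa^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The unknown is $f=(f_\pm,f_2,f_3)$. We norm it so that the unit ball is
$$\|\av{f_\pm}\|<\kappa^{-3/4},\qquad \|f_\pm-\av{f_\pm}\|,\ \|f_2\|<\kappa^{-1/2},\qquad\|f_3\|<\kappa^{-1/4}.$$
Given $f$, define in turn
\begin{gather*}
h=h_\mu+\mathcal L^{-1}f_3,\qquad V=(\gamma+\av{f_2})V[h],\qquad
\beta_\pm=\pm\partial_x^{-1}\Big(\frac Vh-f_2\Big)+\frac\kappa2(e_1-\av{e_1})+\int_{t_1}^t\av{f_\pm},\\
v_\pm=\partial_x^{-1}\Big(\partial_t\beta_\pm\pm\frac V2\partial_x\beta_\pm-f_\pm\Big),\qquad
T_\pm=1+\frac{\beta_\pm}\kappa,\qquad u_\pm=\pm\frac V2+\frac{v_\pm}\kappa .
\end{gather*}
The last equation of \eqref{two} holds identically. The others are equivalent to $f=\Gamma(f)$, where
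\begin{align*}
\Gamma_\pm&=\kappa e_\pm+\kappa^{-1}(\beta_\pm\partial_xv_\pm-v_\pm\partial_x\beta_\pm),\qquad\qquad
\Gamma_2=-(v_+-v_-)/(\kappa h),\\
\Gamma_3&=2\kappa\gamma^{-2}e_0-\partial_x\big(h\big[\gamma^{-2}(v_++v_-)-W[h]\big]\big)-\mathcal N .
\end{align*}
Here $\mathcal N$ is the second order Taylor remainder of $\partial_x(hW[h])$ at $h_\mu$.

On the unit ball, Lemma \ref{linear} gives $\|h-h_\mu\|\le L\kappa^{-1/4}$. Hence $|h|\ge c\delta$, and
$$\|\mathcal N\|\le L\kappa^{-1/2},\qquad \|\beta_\pm-\av{\beta_\pm}\|+\|v_\pm\|\le L,\qquad\|\av{\beta_\pm}\|\le C\kappa^{1/4}.$$
In the sum $v_++v_-$ the main time derivatives cancel:
$$v_++v_-=V\partial_x^{-1}(V/h-f_2)+\partial_x^{-1}(\kappa\partial_te_1-f_+-f_-).$$
Therefore $\|v_++v_--\gamma^2W[h]\|\le L\kappa^{-1/2}$. The term $\av{\beta_\pm}\partial_xv_\pm$ has mean zero, so we arrive at
$$\|\av{\Gamma_\pm}\|+\|\Gamma_2\|\le L\kappa^{-1},\qquad\|\Gamma_\pm\|\le L\kappa^{-3/4},\qquad\|\Gamma_3\|\le L\kappa^{-1/2}.$$
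Thus $\Gamma$ maps the unit ball into the ball of radius $L\kappa^{-1/4}\le\frac18$. Lemma \ref{iter} applies, and lowers $\varsigma$ by $CN^{-5}$ in total. The bounds above give \eqref{twobounds}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
\textbf{Step 1: Expansion in $\alpha$.}
Regard $Y$ and $b$ as independent functions with $|Y|,|b|,|y|<5$. By the contour shift, $\alpha\psi[Y]$ is holomorphic in $|\alpha|<1/L$ and bounded there by $\kappa L$. Its first two Taylor coefficients give
\begin{equation}\label{expand}
\psi[Y]=\frac\kappa{4\alpha}\big(y\,\cH\mathsf T-\cH\mathsf Q\big)+\psi_{\rm loc}+\alpha\mathcal R,\qquad |\mathcal R|\le\kappa L,
\end{equation}
where $\mathsf T=\int b\,d\pi$, $\mathsf Q=\int bY\,d\pi$, and
$$\psi_{\rm loc}=-\frac\kappa4\int\epsilon\,\big(y-Y(x,m_*)\big)^2\,\partial_xb(x,m_*)\,d\pi(m_*).$$
The remainder $\mathcal R$ is holomorphic in $(Y,b)$ and vanishes on the flat state $(m,1)$. By the Schwarz lemma it inherits the weight $e^\sigma$ from $(Y-m,b-1)$. On the sheets, $\theta\partial_m$ falls either on $y=Y(x,m)$ or on the jump of $\epsilon$. So $k$ such derivatives of $\mathcal R$ are controlled by $k$ derivatives of $Y$ and $k-1$ derivatives of $b$, with the same power of $N$ and a constant depending on $k$.

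\smallskip
\textbf{Step 2: Parametrization.}
The unknown is $\mathbf e=(e,e_2,e_3,\check e)$, in the ball of radius $\theta^{3/4}$. Here $e$ is as in Lemma \ref{thin}, and $e_2,e_3$ depend on $(x,t)$. The function $\check e(x,m,t)$ has zero $\pi$-average on each sheet and is measured in $\|\cdot\|_{\varsigma,k-1}$.

Let $h,T_\pm,u_\pm$ be given by Lemma \ref{thin}, and let $T^0_\pm,u_\pm^0$ be their values for $e=0$. On $J_\pm$ put $b=T_\pm+\check b$, where
$$\partial_t\check b+u^0_\pm\partial_x\check b-\check b\,\partial_xu_\pm^0=\check e,\qquad\check b|_{t=t_1}=0 .$$
By the first equation of \eqref{two}, the $x$-derivative of the flow of $u^0_\pm$ is a ratio of two values of $T^0_\pm$, up to an exponentially small error. It is therefore $1+O(\kappa^{-1/2})$. Complex $t$ and $\mu$ move the characteristics by $O(\varrho_1+\kappa^{-1})$. So the backward characteristics stay in the domain, and $\|\check b\|\le C\kappa\|\check e\|$. Note that $\int_{J_\pm}b\,d\pi=T_\pm$.

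Next define the centre line $\bar y$ and a function $\bar\psi$ by
$$\av{\bar y}=\int_{t_1}^t\av{e_2},\qquad
\partial_x\Big[(T_++T_-)\bar y+\frac h2(T_+-T_-)-e_3\Big]=0,\qquad
\bar\psi=\partial_x^{-1}(e_2-\partial_t\bar y).$$
Both have norm at most $L\kappa^{-1/2}$. Set $y_\pm=\bar y\pm h/2$ and $Y=y_\pm+\int_{\pm1/2}^mdm/b$ on $J_\pm$. Finally put
$$\psi^0=\frac\gamma2y^2+U(x,t)y+P(x,t)+\psi_{\rm loc}.$$
In the gap $\psi^0_{yy}=\gamma+\frac\kappa2\partial_x(T_+-T_-)$ is independent of $y$. We choose $U$ and $P$ so that there
\begin{equation}\label{psi0}
\psi^0=\bar\psi+\frac{u_++u_-}2(y-\bar y)+\frac{\psi^0_{yy}}2\Big((y-\bar y)^2-\frac{h^2}4\Big).
\end{equation}

\smallskip
\textbf{Step 3: The fixed point.}
In this step we leave aside the errors $2^{-N^2}$ of Lemma \ref{thin}. By \eqref{two} and \eqref{psi0}, $\psi^0_y(x,y_\pm)=u_\pm$. Put $\check u=\psi_y^0(x,Y)-\psi^0_y(x,y_\pm)$. Since $\psi^0_{yy}=\gamma-\frac\kappa2\int\epsilon\,\partial_xb\,d\pi$ is bounded by $\kappa L$, we have $|\check u|\le\theta\kappa L$. Let $g_\alpha=g-\alpha\partial_x[\mathcal R(x,Y)]$ and $U_0=\av U$. In view of \eqref{expand}, it suffices to achieve
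\begin{equation}\label{goal}
\partial_tY+\partial_x[\psi^0(x,Y)]=g_\alpha,\qquad
\frac\kappa{4\alpha}\cH\mathsf T=U-\av U,\qquad -\frac\kappa{4\alpha}\cH\mathsf Q=P-\av P .
\end{equation}
The first equation holds if it holds at $m=\pm\frac12$ and its $m$-derivative holds. That derivative reads
$$\partial_tb+u_\pm\partial_xb-b\,\partial_xu_\pm=E,\qquad E:=-b^2\partial_mg_\alpha-\check u\,\partial_xb+b\,\partial_x\check u .$$
Consequently \eqref{goal} follows from the fixed point equations
\begin{gather*}
e_\pm=\int_{J_\pm}E\,d\pi,\qquad
\check e=E-\int_{J_\pm}E\,d\pi-(u_\pm-u_\pm^0)\partial_x\check b+\check b\,\partial_x(u_\pm-u^0_\pm),\\
e_0=g_\alpha|_{m=\frac12}-g_\alpha|_{m=-\frac12},\qquad e_2=\tfrac12\big(g_\alpha|_{m=\frac12}+g_\alpha|_{m=-\frac12}\big),\\
e_1=-\frac{4\alpha}\kappa\cH U,\qquad e_3=\frac{4\alpha}\kappa\cH P-\sum_\pm\int_{J_\pm}b\,(Y-y_\pm)\,d\pi .
\end{gather*}
Apart from $g$, all right sides vanish on the flat state, so they carry the weight $e^\sigma$. The Schwarz lemma gives $\|u_\pm-u_\pm^0\|\le\kappa^2\|e\|$, so the two terms containing $u_\pm-u^0_\pm$ have norm at most $\kappa^C\theta^{3/2}$. Every other term has a factor $\theta$, $\alpha/\theta$ or $\|g\|/\theta$. The right sides thus have norm at most $C_k\kappa^C\theta$, with $C$ absolute. This is less than $\theta^{3/4}/8$ if $p_3$ is large.

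We apply Lemma \ref{iter}. Each step lowers $\varsigma$ by at most $2N^{-4}$, so the total loss is below $\varsigma/2$. All defects enter \eqref{kin} multiplied by powers of $N$, because $|\alpha|\ge S^{-2}$. This proves \eqref{kin}. The bounds on $Y$ and \eqref{gap} follow from \eqref{two}, \eqref{twobounds}, \eqref{expand} and \eqref{psi0}. The last assertions of the proposition hold at every step of both iterations.
\end{proof}

\section{The cascade and the blow-up}\label{S4}

Let $N'=N\log N$. Primes mark the quantities attached to $N'$. The induction step is the following; $C^M$ norms are taken in space and time.

\begin{proposition}\label{step}
For every integer $M\ge1$ there is $N_*(M)$ with the following property. Let $(\psi,A)$ have an $N$-saddle with window $\mathcal W$, where $N\ge N_*(M)$. Then there are smooth $\tilde\psi,\tilde A$, supported in $\mathcal W$, such that $(\psi+\tilde\psi,A+\tilde A)$ has an $N'$-saddle with window $\mathcal W'\subset\mathcal W$. Moreover, the functions
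$$\tilde B=\nabla^\perp\tilde A,\qquad\tilde{\mathcal V}=\mathcal V(\psi+\tilde\psi,\tilde A)-\mathcal V(\psi,0),\qquad\tilde{\mathcal T}=\mathcal T(\psi+\tilde\psi,\tilde A)$$
satisfy $\|\tilde B|_{t=0}\|_{L^\infty}\ge N$ and
\begin{equation}\label{small}
\|\tilde{\mathcal V}\|_{C^M}+\|\tilde{\mathcal T}\|_{C^M}+\|\tilde B\otimes\nabla\tilde{\mathcal T}\|_{C^M}
+\|\nabla\tilde\psi\|_{L^\infty}+\sup_t\|\tilde B\|_{L^M}\le N^{-1}.
\end{equation}
\end{proposition}

The proof occupies Subsections \ref{coords}--\ref{new}. Constants may now depend on $M$, on $a$ and on the number of derivatives taken, which is finite for each $M$.

A function is \emph{moderate} if each of its derivatives is bounded by some $R^C$, and its Taylor coefficients at the spatial origin extend holomorphically, with such bounds, to a $c\varrho/\omega$-neighbourhood of the time interval. The small parameter of this section is
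$$\fd=e^{-N/(100M)} .$$
It is smaller than every fixed power of $1/R$. We write $O(\fd^j)$ for $\fd^j$ times a moderate function. We fix $j_*=1000M(M+10)$ and call $O(\fd^{j_*})$ \emph{negligible}.

\subsection{Coordinates along the unstable curve}\label{coords}
Let $t_0=-4N/\omega$. In the variables of Definition \ref{saddle}, let $y=x/4+Z$ be the material curve of $\psi$ with $Z=0$ at time $t_0$. By \eqref{model} and (S2), along its particles and in the time $\omega t$,
$$\dot Z=-w_0'Z+O(Z^2+N^{-20}),\qquad \dot Z_x=-2w_0'Z_x+O(|Z|+Z_x^2+N^{-20}).$$
The particles move outward at $|x|=N^2$, and $w_0'>0$. So the curve remains a graph up to $t=0$, with $|Z|+|Z_x|\le CN^{-18}$. Its horizontal speed $w^\sharp$ is $CN^{-18}$-close to $w_0$ in $C^1$. For $k\ge2$, the derivative of $\partial_x^kZ$ along particles is $-(k+1)w^\sharp_x\partial_x^kZ$ plus terms of lower order, and $w_x^\sharp\ge-CN^{-18}$. At $x=0$ these are ordinary differential equations with holomorphic coefficients. By induction, (S3) and (S4) show that $Z$ is moderate. It is odd in $x$.

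Write the curve as $x_2=\mathcal C(x_1,t)$. Put $\upsilon(t)=\partial_1\mathcal C(0,t)$ and $\jmath=\sqrt{1+\upsilon^2}$. Then $|\upsilon|\le S^{-1}$ and $|\dot\upsilon|\le\omega N^{-17}S^{-1}$. Introduce coordinates $(s,n)$ by
$$x_1=(s-\upsilon n)/\jmath,\qquad x_2=\mathcal C(x_1,t)+\jmath n,\qquad |s|\le N^{3/2}\ell,\quad|n|\le\fd^2 .$$
This map is odd and area preserving, and its differential at the origin is a rotation. In these coordinates the particles of $\psi$ move by $\dot s=K_n$, $\dot n=-K_s$, where $K=nw(s,t)+n^2K_2(s,n,t)$ is moderate. We have $|w|\le\omega\ell$ and
\begin{equation}\label{K}
\begin{gathered}
-N^{-17}\le w_s/\omega\le\tfrac14+N^{-17},\qquad |w_s(0,t)/\omega-\tfrac14|\le N^{-17},\\
\big|2K_2(0,0,t)/(\omega S)-H_{yy}(0,0,\omega t)\big|\le CS^{-2}.
\end{gathered}
\end{equation}
The last two bounds hold for complex $t$ as well. The argument used for $Z$ shows that the inverse of $\partial_t+w\partial_s$, with zero data at $t_0$, preserves moderate functions.

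The distance between the two sheets will be the solution $\lambda(s,t)$ of
$$\lambda_t+(w\lambda)_s=0,\qquad\lambda|_{t=t_0}=\fd^3 .$$
Put $\varepsilon=\lambda(0,0)=\fd^3e^{-N+o(1)}$. Then $\log\lambda$ is moderate and $\varepsilon/2\le\lambda\le2\fd^3$. We also set
$$\alpha_0=\frac{\delta^2}{\delta_*S'},\qquad \varepsilon_0=\varepsilon\sqrt{\kappa\theta\omega S/\alpha_0},\qquad \fe=\lambda/\fd^2 .$$

\subsection{The straight sheets}\label{straight}
We describe the new fields by a label $m\in\RR$:
\begin{equation}\label{ansatz}
n=\lambda y,\qquad y=\cY,\qquad\tilde\psi=\varepsilon^2\Psi,\qquad\tilde A=\varepsilon_0\,\fc\,\fa(m).
\end{equation}
Here $\cY,\Psi,\fc$ are functions of $(s,m,t)$, and $\cY=m$ for $|m|\ge20$. In Subsection \ref{wavy} they will also depend on $\vartheta\in\TT$, which is finally set equal to $\alpha_0\varepsilon^{-2}\int_0^s\lambda$. This phase is annihilated by $\partial_t+w\partial_s$. We write $\pf$ for derivatives at fixed $m$, and $\partial$ for derivatives at fixed $y$.

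The curves $m={\rm const}$ are material for $\psi+\tilde\psi$ if
\begin{equation}\label{Yeq}
(\pf_t+w\pf_s)\cY+\big(\lambda^{-1}\pf_s+\alpha_0\varepsilon^{-2}\pf_\vartheta\big)\big(\lambda^2\cY^2K_2+\varepsilon^2\Psi\big)=0 .
\end{equation}
If so, and if $\fc$ is independent of $\vartheta$, then $\tilde{\mathcal T}=0$ follows from
\begin{equation}\label{ceq}
(\pf_t+w\pf_s)\fc+\big(\partial_n(n^2K_2)+\varepsilon^2\lambda^{-1}\partial_y\Psi\big)\pf_s\fc=0\qquad(|m|\le1).
\end{equation}

Let $\mathcal S^\rho$ be the class of $F$ such that each $\partial_m^jF$ obeys the bounds of a moderate function of $(s,t)$, multiplied by
$$(1+|m|)^{\rho-j}(1+|\fe m|)^C .$$
If $F$ depends on $\vartheta$, we also require $\pf_\vartheta F\in\mathcal S^{-\infty}=\bigcap_\rho\mathcal S^\rho$. Note that $\fe\,\mathcal S^\rho\subset\mathcal S^{\rho-1}$, and that $\int_0^m$ maps $\mathcal S^\rho$ to $\mathcal S^{\rho+1}$ when $\rho>-1$ and there is no $\vartheta$. We seek $\Psi\in\mathcal S^{3/2}$. All given coefficients are replaced by their Taylor polynomials in $n=\fd^2\fe y$, which causes negligible errors on $|n|\le\fd^2$.

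Call a map \emph{admissible} if it is a finite composition of the following operations: sums, products, differentiations, multiplication by moderate coefficients, division by $\partial_m\cY$ (always at least $c\delta$ in modulus), integrations in $m$ or $\vartheta$, and the operators of Lemma \ref{Glemma}. An admissible map takes moderate inputs to moderate outputs. It takes inputs that differ by $O(\fd^j)$ to outputs that differ by $O(\fd^j)$. It is local in $(s,t)$.

By Lemma \ref{struct}, up to negligible errors,
\begin{equation}\label{div}
-\lambda^4\varepsilon^{-2}\tilde{\mathcal V}=\partial_y^2\mathcal F+\partial_\vartheta\mathcal G,
\end{equation}
where $\mathcal F,\mathcal G\in\mathcal S^{-1/2}$ are admissible functions of $(\cY,\Psi,\fc)$. When nothing depends on $\vartheta$, we have $\mathcal F=\mathsf k\,\partial_y^2\Psi+\fd\mathcal F_1$. Here $\mathcal F_1$ is admissible and $\mathsf k=|\nabla n|^4|_{n=0}\ge\frac12$.

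Let $\fc_0$ be transported by $w$ from $\chi(s/\ell)$ at time $t_0$. Starting from $(\cY,\Psi,\fc)=(m,0,\fc_0)$, we iterate as follows.
\begin{itemize}
\item The new $\Psi$ is the double $y$-primitive of $-\fd\mathcal F_1/\mathsf k$ from $m=0$.
\item The new $\cY$ and $\fc$ solve \eqref{Yeq} and \eqref{ceq} with data $m$ and $\fc_0$ at $t_0$. The second term of each equation is evaluated at the old iterate and multiplied by $\chi(m/2)$.
\end{itemize}
These second terms contain a factor $\lambda$ or $\varepsilon^2/\lambda$. So the iteration map is a constant plus $\fd$ times maps that preserve differences $O(\fd^j)$, and consecutive iterates differ by $O(\fd),O(\fd^2),\dots$. After $j_*$ steps we obtain
$$\cY^0=m+O(\fd),\qquad\Psi^0=O(\fd)\ \text{ in }\mathcal S^{3/2},\qquad \fc^0=\fc_0+O(\fd).$$
For these functions $\mathcal F$ is negligible, and so are the errors in \eqref{Yeq} and \eqref{ceq} on $|m|\le1$. By induction, $\fc^0=\fc_0$ wherever $\fc_0$ is locally constant, and $\Psi^0$ is supported in $\supp\fc_0\subset\{|s|\le5N\ell\}$.

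\subsection{The corrugated sheets}\label{wavy}
Define
$$\alpha=\alpha_0\frac{\lambda(0,t)^2}{\varepsilon^2},\qquad \gamma=\frac{2e^{at}K_2(0,0,t)}{\omega S},\qquad
\hat t=\int_0^te^{-at}\omega S\alpha\,dt,\qquad\fm=e^{-at}\omega S\frac\alpha{\alpha_0}.$$
We shall use Section \ref{S3} with $(\vartheta,\hat t)$ in place of $(x,t)$, so we check \eqref{hyp}. By \eqref{K}, $\dot\alpha/\alpha=-(\frac12+o(1))\omega$. Hence $\sigma$ reaches $-N^2$ when $\alpha$ is comparable to $\kappa N^2/S$. This is much less than $\theta^2$ if $p_4$ is large, and it happens at a time with $\omega|t|\le C\log N$. Since $S\alpha_0\ge\delta^{5/4}$, a complex distance $\varrho_1$ in $\hat t$ corresponds to at most $2\delta^{1/4}\varrho/\omega$ in $t$. So \eqref{hyp} follows from \eqref{K} and (S4).

Let $z=(\varepsilon\fd)^{-1}\int_0^s\lambda$, which is also annihilated by $\partial_t+w\partial_s$. The \emph{active zone} is $|z|\le1$, $\sigma\ge-N^2$. There $s=O(\fd)$ and $\fc^0=1$, and $\fm^{\pm1}$ are moderate. In the equations we replace the coefficients, as well as $\cY^0$ and $\Psi^0$, by their Taylor polynomials in $\fd z$. The errors are negligible and the polynomials are holomorphic in $\hat t$. In the active zone, ``moderate'' now means holomorphic in $(\vartheta,\hat t)\in\Omega_\varsigma$ for some $\varsigma>0$ independent of $N$, with all $z$-derivatives bounded by powers of $R$.

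Proposition \ref{cell} gives $Y$ only on $J_\pm$. We extend it to a function $\mathbf EY$ of $m\in\RR$ by
$$\partial_m\mathbf EY=1+\chi_J(\partial_mY-1)+k_0\chi_0+k_+\chi_++k_-\chi_- .$$
The even cut-off $\chi_J$ is supported in $J_+\cup J_-$ and equals $1$ on their middle thirds. The even function $0\le\chi_0\le1$ is supported in $(-\frac12,\frac12)$ and has integral $1-\theta$. The functions $0\le\chi_\pm\le\frac1{10}$ are mirror images, supported in $\pm(1,20)$, with integral $1$. We fix $k_0,k_\pm$ and the constant of integration by asking that $\mathbf EY=Y$ on $\supp\fa'$ and $\mathbf EY=m$ for $|m|\ge20$. Then $\mathbf E$ is affine, $|k_\pm|\le3$ and $|k_0+1-h_\mu|\le C\kappa^{-1/6}$. Hence $\operatorname{Re}\partial_m\mathbf EY\ge c\delta$.

Take the amplitude $\mu=\chi(2z)$. The unknown is $X=(\varphi,g)$, with $\varphi\in\mathcal S^{3/2}$. For each $z$ let $(Y,U_0)$ be given by Proposition \ref{cell}, and set
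\begin{equation}\label{full}
\cY=\cY^0+(\mathbf EY-m),\qquad\Psi=\Psi^0+\fm\big(\psi[\cY]+U_0\cY\big)+\varphi,\qquad\fc=1 .
\end{equation}
Let $\mathcal F_0,\mathcal G_0$ be the principal parts in Lemma \ref{struct}(ii), and define
$$(F_1,G_1)=(\mathcal F,\mathcal G)(\cY,\Psi,1)-(\mathcal F_0,\mathcal G_0)(\cY,\Psi-\Psi^0).$$
Since $\psi[\cY]$ solves \eqref{stokes} exactly, the right side of \eqref{div} equals
\begin{equation}\label{res1}
\Delta_\alpha^2\varphi+\partial_y^2F_1+\partial_\vartheta G_1 .
\end{equation}
Next divide \eqref{Yeq} by $d\hat t/dt$. If we freeze $\lambda$ and $K_2$ at $s=n=0$ and drop $\lambda^{-1}\pf_s$, its left side becomes $\pf_{\hat t}\cY+\pf_\vartheta(\frac\gamma2\cY^2+\Psi/\fm)$. So on $\supp\fa'$, up to the error in \eqref{kin}, the full left side equals
\begin{equation}\label{res2}
g+\fm^{-1}\pf_\vartheta\varphi+g_1 .
\end{equation}
Here $g_1$ collects the terms just dropped and those due to $\cY^0-m$ and $\Psi^0$. Each of $F_1,G_1,g_1$ is $\fd$ times an admissible function of $(Y,U_0,\varphi)$. With the operator $\mathbf G$ of Lemma \ref{Glemma}, define
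$$\Gamma(X)=(\varphi^+,g^+),\qquad\varphi^+=-\mathbf G(F_1,G_1),\qquad g^+=-\fm^{-1}\pf_\vartheta\varphi^+-g_1 .$$

Let $\Gamma^0$ be the value of $\Gamma$ when $X=0$ and $\mu$ is replaced by $0$. In that case \eqref{full} reduces to the straight sheets. Then $F_1=\mathcal F$ and $g_1$ are negligible, and $G_1$ does not contribute because nothing depends on $\vartheta$. So $\Gamma^0$ is negligible.

Iterate $X_{j+1}=\Gamma(X_j)-\Gamma^0$ from $X_0=0$. Proposition \ref{cell}, with Cauchy's inequalities in $(\mu,g)$ for the $z$-derivatives, gives two facts. First, $(Y-m,U_0)$ is $e^\sigma$ times a moderate function. Second, a change $e^\sigma O(\fd^j)$ in $g$ causes a change $e^\sigma O(\fd^j)$ in $(Y,U_0)$. Admissible maps are local in time, so they keep the factor $e^\sigma$ in differences. By induction,
$$X_{j+1}-X_j=e^\sigma O(\fd^{j+1}).$$
In particular $\|g\|<\theta^2$ throughout. Each step shrinks $\varsigma$ by a fixed factor, and we stop at $X_{j_*}$. Then \eqref{res1} and \eqref{res2} are negligible.

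The differences $\cY-\cY^0$ and $\Psi-\Psi^0$ vanish for $|z|\ge\frac12$, and they are $e^\sigma$ times moderate functions. We cut them off smoothly in $-N^2\le\sigma\le1-N^2$, at a negligible cost, and add them to the functions $\cY^0,\Psi^0$ of Subsection \ref{straight}. Every operation used commutes with $(s,\vartheta,m)\mapsto-(s,\vartheta,m)$. So $\cY$ is odd, and $\tilde\psi,\tilde A$ are even.

\subsection{Cut-offs and the proof of \eqref{small}}
Multiply $\tilde\psi$ by $\chi(n/\fd^2)$. Then multiply $\tilde\psi$ and $\tilde A$ by a function of $t$ that rises from $0$ to $1$ inside $(t_0,t_0+1/\omega)$. Both are now smooth and supported in $\mathcal W$, away from its lateral and initial boundary. We consider three regions.
\begin{itemize}
\item Where both cut-offs equal $1$, $\lambda^4\varepsilon^{-2}\tilde{\mathcal V}$ and $\tilde{\mathcal T}$ are negligible. A space or time derivative costs at most $R^C/\varepsilon\le e^{2N}$. By the choice of $j_*$, the first three terms of \eqref{small} are below $e^{-N}$ here.
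\item For $t\le t_0+1/\omega$ we have $\lambda\ge\fd^3/2$. So $|\tilde\psi|+|\tilde A|\le R^C\varepsilon$, and a derivative costs $R^C\fd^{-3}$.
\item For $\fd^2/2\le|n|\le\fd^2$ we have $\tilde A=0$ and $|\tilde\psi|\le R^C\varepsilon^2\fe^{-3/2}\le R^C\varepsilon^{1/2}$. The dependence on $\vartheta$ is negligible here, since $\pf_\vartheta\Psi\in\mathcal S^{-\infty}$. So a derivative costs $R^C\fd^{-2}$.
\end{itemize}
In the last two regions, $\tilde\psi$ and $\tilde A$ are therefore at most $R^C\varepsilon^{1/2}\fd^{-3(M+4)}\le e^{-N/4}$ in $C^{M+4}$. With (S3), this bounds the first three terms of \eqref{small} by $e^{-N/5}$.

Everywhere $|\nabla\tilde\psi|\le R^C\varepsilon^{1/2}$. The field $\tilde B$ is bounded by $R^C\varepsilon/\lambda$ and supported in $|n|\le3\lambda$, so $\|\tilde B\|_{L^M}\le R^C\varepsilon^{1/M}$. Thus \eqref{small} holds with an exponentially small right side. At $t=0$ we have $\max|\tilde B|\ge c\varepsilon_0/(\theta\varepsilon)\ge N$.

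\subsection{The new saddle}\label{new}
As new axes take the $s$ and $n$ directions at the origin at $t=0$. Put
$$\ell'=\delta_*S'\varepsilon,\qquad\omega'=\omega\,\gamma(0)V[h_*]\,\frac{S}{\delta_*S'} .$$
Then $e^{-2N}\le\ell'\le e^{-N}$ and $N^{99}\le\omega'/\omega\le N^{100}$. So $\ell'$ and $\omega'$ lie in the required ranges, and $\mathcal W'\subset\mathcal W$.

On $\mathcal W'$ we have $\mu=1$, $\omega|t|\le N^{-97}$ and $|\sigma|\le1/\kappa$. By \eqref{K} and (S4), the quantities $\gamma/\gamma(0)-1$, $\lambda/\varepsilon-1$, $e^{at}-1$ and $S'(\upsilon-\upsilon(0))$ are at most $CN^{-97}$. Hence $(\vartheta/\delta^2,y/\delta_*)$ agree with the new window variables up to $N^{-90}$ in $C^2$. Modulo a function of time,
$$\psi+\tilde\psi=\varepsilon^2\fm\Big(\frac\gamma2y^2+U_0y+\psi[Y]+O(\fd)\Big)+q_1sn+q_2(s^2+n^2).$$
Here $|q_1(t)|\le\omega$ is the old strain and $|q_2(t)|\le\omega/S$ comes from the rotation of the frame. In the new units these two terms have coefficients at most $N^{-98}$. We now insert \eqref{gap}, the bound $|h_1-h_*|\le L/\kappa$, and \eqref{shape}. Since
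$$\varepsilon^2\fm(0)\,\gamma(0)V[h_*]\,\delta_*=\omega'\ell'^2/S',$$
we obtain (S2) for the new function $H'$, even with $N^{-70}$ on the right. Since $\Theta/2\ge\frac14+|x|/4$, the new window lies strictly between the sheets. There $\tilde A=\varepsilon_0\fa(0)$, which gives (S1).

By symmetry the origin has $z=\vartheta=m=0$. So the Taylor coefficients of $\tilde\psi$ at the origin are rational expressions in those of $\Psi$, $\cY$, $\lambda$ and the coordinate map. They are bounded by $e^{CN}$ and holomorphic up to a distance $c\varrho_1$ in $\hat t$, that is, up to $c\delta^{-1/2}\varrho/\omega'$ in $t$. At a distance up to $2\varrho/\omega'$ from the new time interval, the estimates above still hold at the origin. Moreover, \eqref{gap} and \eqref{K} give there
$$\big|H'_{yy}(0,0,\omega't)-H_{yy}(0,0,\omega t)/\gamma(0)\big|\le\kappa^{-1/7}.$$
By Cauchy's inequality, the derivative of $H'_{yy}(0,0,\cdot)$ is at most $2\omega/\omega'+\kappa^{-1/7}/\varrho\le1$.

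It remains to get the bounds (S3) to all orders with fixed constants. So far each derivative of $\tilde\psi$ is bounded by $e^{CN}$, with $C$ depending on its order. Let $\epsilon_1=\exp(-N(\log N)^{1/4})$. Let $\tilde\psi_1$ be the spatial Taylor polynomial of $\tilde\psi$ of degree $M+4$ at the origin. Let $\tilde\psi_2$ be the mollification of $\tilde\psi$ at scale $\epsilon_1^{M+5}$, with a fixed kernel that is even in space and uses only earlier times. Replace $\tilde\psi$ by
$$\chi(|x|/\epsilon_1)\,\tilde\psi_1+\big(1-\chi(|x|/\epsilon_1)\big)\tilde\psi_2,\qquad x=(x_1,x_2).$$
This changes $\tilde\psi$ by at most $\epsilon_1e^{CN}$ in $C^{M+4}$, so \eqref{small} and (S2) persist. The Taylor coefficients at the origin are unchanged up to order $M+4$ and vanish beyond it. On $\mathcal W'$ the new function satisfies $|\partial^\beta\tilde\psi|\le\frac12C_\beta\epsilon_1^{-(M+6)(1+|\beta|)}$ for every $\beta$. Here $C_\beta$ comes only from $\chi$, the kernel, and Cauchy's inequalities in time. We enlarge $C_\beta$ so that it also covers the derivatives of $H_0$. Since $\epsilon_1^{-(M+6)}\le R'$ and $2R\le R'$, we obtain (S3) and (S4). Proposition \ref{step} is proved.\qed

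\subsection{Proof of Theorems \ref{main} and \ref{mainMHD}}
Take $N_0$ large, $\ell=N_0^{-3}$ and $\omega=S=N_0^{p_4}$. Let $A_0=0$. Let $\psi_0$ be smooth, even, supported in the unit ball, zero near $t=-T$, and such that $H=H_0$ on the window. This is an $N_0$-saddle. Put $N_{j+1}=N_j\log N_j$, and let $M_j$ be the largest $M\le N_j$ with $N_*(M)\le N_j$. Then $M_j\to\infty$ and $\sum N_j^{-1}<\infty$. Apply Proposition \ref{step} repeatedly and set
$$\psi=\psi_0+\sum_j\tilde\psi_j,\qquad A=\sum_j\tilde A_j .$$
The $j$th terms vanish for $t\le-5N_j/\omega_j$, and these times tend to $0$. So $\psi$ and $A$ are smooth for $t<0$.

By (S1), each layer is supported where all earlier $\tilde A_j$ are constant. Hence the fields $\tilde B_j$ have disjoint supports, and
$$\mathcal V=\mathcal V(\psi_0,0)+\sum_j\tilde{\mathcal V}_j,\qquad\mathcal T=\sum_j\tilde{\mathcal T}_j,\qquad
B\otimes\nabla^\perp\mathcal T=\sum_j\tilde B_j\otimes\nabla^\perp\tilde{\mathcal T}_j .$$
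By \eqref{small} these three series converge in $C^\infty(\RR^2\times[-T,0])$. Also $u$ is bounded, and $B$ is bounded in every $L^q$ with $q<\infty$. Each $\tilde B_j$ is continuous up to $t=0$, so $\liminf_{t\uparrow0}\|B(t)\|_{L^\infty}\ge N_j$ for every $j$.

The function $\mathcal V$ has compact support and zero spatial integral. So $\mathcal V=\nabla^\perp\cdot f_u$ for a smooth compactly supported $f_u$ that vanishes near $t=-T$. With a suitable pressure,
$$u_t+u\cdot\nabla u-\Delta u+\nabla p=e^{-at}B\cdot\nabla B+f_u,\qquad B_t+u\cdot\nabla B-B\cdot\nabla u=\nabla^\perp\mathcal T .$$
For $a=0$ this is \eqref{MHD}. For \eqref{OB} we put
$$\mathbf C=\mu_1^{-1}e^{-at}B\otimes B+\phi I,\qquad\phi=\tfrac{\mu_2}2\big(1-\chi(|x|/2)\big)+\chi(|x|/2)\,\phi_0(t).$$
Here $\phi_0$ is smooth and positive on $[-T,0)$ and equals $\mu_2/2$ near $-T$. We let it decay so fast that $\phi_0$ and $\phi_0D(u)$ tend to zero with all derivatives as $t\uparrow0$. This is possible because $u$ is smooth for $t<0$: use a partition of unity in time with rapidly decreasing coefficients. Then $\mathbf C>0$ for $t<0$, and $\tau=\mathbf C-\frac{\mu_2}2I$ solves \eqref{OB} with zero data and
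$$f_\tau=\mu_1^{-1}e^{-at}\big(B\otimes\nabla^\perp\mathcal T+\nabla^\perp\mathcal T\otimes B\big)+\big(\phi_t+a\phi-\tfrac{a\mu_2}2\big)I-2\phi_0D(u).$$
All sources are smooth up to $t=0$, and Borel's lemma extends them smoothly, with compact support, to later times. The usual $L^2$ estimate shows that ours is the only strong solution with these data and sources.\qed

\section{Appendix}

We prove the two calculus lemmas used in Section \ref{S4}.

\begin{lemma}\label{struct}
For the ansatz \eqref{ansatz} with $\Psi\in\mathcal S^{3/2}$, identity \eqref{div} holds on $|n|\le\fd^2$ up to negligible errors, with admissible $\mathcal F,\mathcal G\in\mathcal S^{-1/2}$. Modulo $\fd$ times admissible maps:

(i) if nothing depends on $\vartheta$, then $\mathcal F=|\nabla n|^4|_{n=0}\,\partial_y^2\Psi$;

(ii) in the active zone, with $\fc=1$ and $\fa=\fa(m)$, the pair $(\mathcal F,\mathcal G)$ equals
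\begin{align*}
\mathcal F_0&=\Delta_\alpha\Psi-\fm\kappa\theta\,\partial_\vartheta\fa\,\partial_y\fa,\\
\mathcal G_0&=\alpha^2\partial_\vartheta\Delta_\alpha\Psi+\fm\kappa\theta\big[\partial_y\big((\partial_y\fa)^2-\alpha^2(\partial_\vartheta\fa)^2\big)+\alpha^2\partial_\vartheta(\partial_\vartheta\fa\,\partial_y\fa)\big].
\end{align*}
\end{lemma}

\begin{proof}
In Cartesian coordinates $-\tilde{\mathcal V}=\sum\partial_i\partial_j\mathsf P_{ij}$. The $\mathsf P_{ij}$ are linear combinations of $\Delta\tilde\psi$, of $e^{-at}\tilde B\otimes\tilde B$, and of the inertial terms $\partial_t\tilde\psi$, $\nabla\psi\otimes\nabla\tilde\psi$ and $\nabla\tilde\psi\otimes\nabla\tilde\psi$. On functions of $(s,\vartheta,y,t)$,
\begin{equation}\label{chain}
\lambda\partial_i=(\partial_in)\,\partial_y+(\partial_is)\,\alpha_0\frac{\lambda^2}{\varepsilon^2}\,\partial_\vartheta+(\partial_is)\,\lambda\Big(\partial_s-\frac{\lambda_s}\lambda y\partial_y\Big).
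\end{equation}
The derivative $\partial_s$ costs at most $R^C/\fd$, and $\lambda=\fd^2\fe$. So the last term maps $\mathcal S^\rho$ to $\fd\fe\,\mathcal S^\rho\subset\fd\,\mathcal S^{\rho-1}$. The operator $\lambda\partial_t$, taken at a fixed physical point, has the same form with the additional term $\lambda\partial_t$ at fixed $(s,\vartheta,y)$. It follows that $\lambda^2\varepsilon^{-2}\mathsf P_{ij}\in\mathcal S^{-1/2}$. The inertial terms lie in $\lambda\mathcal S^{1/2}+\lambda^2\mathcal S^1\subset\fd\,\mathcal S^{-1/2}$.

Now apply the two outer derivatives, and commute every $\partial_y$ and $\partial_\vartheta$ to the left. When $\partial_y$ falls on a coefficient it produces $\lambda\partial_n=\fd^2\fe\,\partial_n$. We obtain
$$-\lambda^4\varepsilon^{-2}\tilde{\mathcal V}=\partial_y^2F+\partial_\vartheta G+\fd\big(\fe\,\partial_yF'+\fe^2F''\big),\qquad F,G,F',F''\in\mathcal S^{-1/2}.$$
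To absorb the last two terms, take any $E\in\mathcal S^{-1/2}$ and write $E\,\partial_m\cY=\bar E+\pf_\vartheta E_1$. Here $\bar E$ is the mean in $\vartheta$ at fixed $m$, and $E_1\in\mathcal S^{-\infty}$ has mean zero. Then
$$\fe E=\partial_y\Big(\fe\int_0^m\bar E+\fe E_1\frac{\pf_\vartheta\cY}{\partial_m\cY}\Big)+\partial_\vartheta\Big(\frac{\fe E_1}{\partial_m\cY}\Big),$$
and both brackets belong to $\mathcal S^{-1/2}$. Using this once for $F'$ and twice for $F''$ gives \eqref{div}.

Modulo terms with a factor $\fd$, we may therefore drop inertia and the last term of \eqref{chain}, and freeze the coefficients at $n=0$. Without $\vartheta$, the remaining magnetic term is that of a function of $n$ alone, and it vanishes. This is (i). In the active zone we may also freeze at $s=0$, where $\nabla s,\nabla n$ form a direct orthonormal frame. The expression $\sum\partial_i\partial_j\mathsf P_{ij}$ is invariant under rotations, so $\lambda\nabla$ can be replaced by $(\alpha\partial_\vartheta,\partial_y)$. The magnetic term then has the coefficient $e^{-at}\alpha\varepsilon_0^2/\varepsilon^2=\fm\kappa\theta$. This is (ii).
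\end{proof}

\begin{lemma}\label{Glemma}
In the active zone, let $\cY-m$ be moderate, bounded by a constant and supported in $|m|\le20$, with $\operatorname{Re}\partial_m\cY\ge c\delta$. There is a linear operator $\mathbf G:\mathcal S^{-1/2}\times\mathcal S^{-1/2}\to\mathcal S^{3/2}$ such that
$$\Delta_\alpha^2\mathbf G(F,G)=\partial_y^2F+\partial_\vartheta G .$$
If $\cY$ and $G$ are independent of $\vartheta$, then $\mathbf G(0,G)=0$. Also $\psi[\cY]\in\mathcal S^{3/2}$. Both $\mathbf G(F,G)$ and $\psi[\cY]$ are computed at fixed $(z,t)$, and they change by $O(\fd^j)$ when $(\cY,F,G)$ does.
\end{lemma}

\begin{proof}
Subtract from $F$ and $G$ their $\vartheta$-means multiplied by $1-\chi(m/100)$. The subtracted parts are functions of $y$ alone. For that of $F$ we take the double primitive from $0$, which lies in $\mathcal S^{3/2}$. That of $G$ contributes nothing.

The remaining parts lie in $\mathcal S^{-\infty}$. On the $k$th mode we convolve them with $\partial_y^2\mathsf G_k$ and $ik\mathsf G_k$ from \eqref{green}; for $k=0$ the kernels are $|y|/2$ and $0$. As in \eqref{psiY}, we write the result as a superposition of graphs, with $|y-y_*|$ replaced by $\sgn(m-m_*)(\cY-\cY_*)$. After the same contour shift, the kernel for $k\ne0$ is bounded by
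$$N^C\exp\big(-|k|/L-c|\alpha||m-m_*|\big).$$
Since $|\alpha|\ge S^{-2}$, these modes give a moderate function which decays rapidly in $m$. The mode $k=0$ gives, on each half line, an affine function of $m$ independent of $\vartheta$ plus a rapidly decaying one. A derivative in $z$ or $m$ falls on $\cY$, on $F$ or $G$, or on the sign, and produces terms of the same kind. The formulas are linear in $(F,G)$ and holomorphic in $\cY$, which gives the claim on differences. The same estimates apply to \eqref{psiY}.
\end{proof}

\end{document}
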